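\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Le}{\mathcal{L}}
\newcommand{\ip}{\mathcal{IP}}
\newcommand{\ep}{\epsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sep}{\operatorname{sep}}

\title{On the critical Hausdorff measure of sums of Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K_1,K_2\subset\R$ be regular Cantor sets and let $s$ be the sum of their Hausdorff dimensions. We prove that if the sets are not resonant, then $\Ha^s(K_1+tK_2)=0$ for every $t$. No separation condition is needed, and the sum may be replaced by any $C^1$ function. For resonant affine sets with strong separation, put $\Delta=\dim_H(K_1-K_1)+\dim_H(K_2-K_2)$. We prove that the set of $t$ for which the measure vanishes has dimension $\min\{1,\Delta\}$, and has positive Lebesgue measure exactly when $\Delta>1$. In particular, almost every projection of the four-corner Cantor set of ratio $\lambda$ has positive measure in the dimension of the set if and only if $\lambda\le 1/9$. This answers a question of Peres, Simon and Solomyak and of Mattila.
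\end{abstract}

\section{Introduction}

Sums of Cantor sets arise in the theory of homoclinic bifurcations, and their dimension is now well understood. Unless there is an arithmetic resonance between the two sets, the dimensions add as long as their sum $s$ is at most one. Less is known about the $s$-dimensional Hausdorff measure of the sum. K.~I.~Ero\u{g}lu \cite{Er} showed that, for affine sets and similarity dimensions, it vanishes exactly when there are pairs of cylinders whose projections overlap arbitrarily well. His criterion has been verified only under additional assumptions on the sets or on their relative size.

In this paper we determine when the measure vanishes. Write $s=\dim_HK_1+\dim_HK_2$ and
\[
Z=\{t\ne0:\ \Ha^s(K_1+tK_2)=0\},\qquad \Delta=\dim_H(K_1-K_1)+\dim_H(K_2-K_2).
\]
There are two cases.

\medskip\noindent\textbf{Theorem \ref{nonres}.} \emph{If $K_1,K_2$ are non-resonant regular Cantor sets, then every $C^1$ image of $K_1\times K_2$ in $\R$ has zero $\Ha^s$ measure. In particular $Z=\R\setminus\{0\}$.}

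\medskip\noindent\textbf{Theorem \ref{res}.} \emph{If $K_1,K_2$ are resonant affine Cantor sets with strong separation, then $\dim_HZ=\min\{1,\Delta\}$, and $Z$ has positive Lebesgue measure if and only if $\Delta>1$.}

\medskip
The first theorem comes from a version of Ero\u{g}lu's criterion that allows overlaps and nonlinear maps. The main step for the second is to show that the quotient of two independent random variables, with homogeneous strongly separated self-similar laws, is absolutely continuous once the dimensions add up to more than one.

We then apply the results to middle Cantor sets. This settles the parameter region left open in \cite{Er}, and with it the problem of the four-corner set. Finally, we show by an example that strong separation in Theorem \ref{res} cannot be replaced by the open set condition.

\section{The measure of the sum in the critical dimension}

\subsection{Background}

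By a \emph{regular Cantor set} we mean the attractor, assumed to have more than one point, of finitely many $C^{1+\alpha}$ maps of a compact interval into itself whose derivatives have modulus in $(0,1)$. The set is \emph{affine} if the maps are affine. \emph{Strong separation} means that the images of the attractor under the maps are disjoint. We assume it only where stated.

Two affine sets with contraction ratios $\lambda_i$ and $\gamma_j$ are \emph{resonant} if all the numbers $\log\lambda_i/\log\gamma_j$ are rational. Y.~Peres and P.~Shmerkin \cite{PSh} proved that otherwise $\dim_H(K_1+tK_2)=\min\{1,s\}$ for all $t\neq0$. So for $s\le1$, Theorem \ref{nonres} says that these sums have measure zero in their own dimension.

Ero\u{g}lu \cite{Er} deduced from his criterion that the measure is zero for two homogeneous sets with the same convex hull. He also showed that it is zero for almost every $t$ such that $(x,y)\mapsto x+ty$ is not injective on $K_1\times K_2$. For non-resonant affine sets, M.~Pourbarat \cite{Po} obtained measure zero for a dense set of $t$ when the maps preserve orientation, and for almost every $t$ under a thickness hypothesis. The counterpart of Theorem \ref{nonres} for self-similar sets with dense rotations is due to Ero\u{g}lu \cite{Er2} and \'A.~Farkas \cite{Fa}.

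In the other direction, Theorem 2.15 of \cite{Er} (in the numbering of the arXiv version), quoted in \cite{Po}, asserts that the measure is positive for almost every $t$ when $s<1/2$ and strong separation holds. For resonant sets this is true, and it is contained in Theorem \ref{res} because $\Delta\le2s$. For non-resonant sets it is false, by Theorem \ref{nonres}. The proof in \cite{Er} allots an arc of $O(\ep r)$ directions to each pair of cylinders of size $r$, and this bound fails for cylinders with a long common prefix. A short independent check is given in the remark after Lemma \ref{collapse}.

The basic resonant example is the four-corner set $C_\lambda\times C_\lambda$, where $C_\lambda$ is the middle-$(1-2\lambda)$ Cantor set. Y.~Peres, K.~Simon and B.~Solomyak \cite{PSS} and P.~Mattila \cite[Problem 1]{Ma} asked for which $\lambda$ almost all its projections have positive $\Ha^s$ measure. The answer was known to be yes for $\lambda<1/9$ and no for $\lambda>1/6$. Recently C.-W.~Liang \cite{Li} extended the negative answer to $\lambda>0.15512\ldots$

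\subsection{The results}

Let $K_1$ and $K_2$ be generated by maps $F_i$ on $J_1$ and $G_j$ on $J_2$. For a word $u=u_1\cdots u_n$ write $F_u=F_{u_1}\circ\cdots\circ F_{u_n}$. Let $x_u$ be its fixed point and put $\chi_1(u)=\log|F_u'(x_u)|$. Define $G_v$, $y_v$ and $\chi_2(v)$ in the same way. The pair is \emph{resonant} if all the numbers $\chi_1(u),\chi_2(v)$ lie in one discrete subgroup of $\R$. For affine sets this agrees with the definition above. We will use the standard bounded distortion estimate
\begin{equation}\label{bd}
\big|\log|F_u'(x)|-\log|F_u'(x')|\big|\le C|x-x'|^\alpha\qquad(x,x'\in J_1),
\end{equation}
with $C$ independent of $u$, and its analogue for $G_v$.

Put $D_i=K_i-K_i$ and $\pi_t(x,y)=x+ty$. The set of $t\ne0$ for which $\pi_t$ is not injective on $K_1\times K_2$ is
\[
\ip=\{x/y:\ x\in D_1\setminus\{0\},\ y\in D_2\setminus\{0\}\}.
\]
Balls are open, and $\Le$ is Lebesgue measure.

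\begin{theorem}\label{nonres}
Let $K_1,K_2$ be non-resonant regular Cantor sets. If $U\subset\R^2$ is open and $\Phi:U\to\R$ is $C^1$, then $\Ha^s\big(\Phi(U\cap(K_1\times K_2))\big)=0$.
\end{theorem}

\begin{theorem}\label{res}
Let $K_1,K_2$ be resonant affine Cantor sets.

\emph{(a)} We have $\dim_HZ\ge\min\{1,\Delta\}$. If $\Delta>1$, then $\Le(Z)>0$.

\emph{(b)} Under strong separation, $Z\subset\ip$ and $\dim_H\ip\le\Delta$. If moreover $\Delta\le1$, then $\Le(\ip)=0$.
\end{theorem}

\begin{corollary}\label{ae}
For affine Cantor sets with strong separation, $\Ha^s(K_1+tK_2)>0$ for almost every $t$ if and only if the sets are resonant and $\Delta\le1$.
\end{corollary}

\noindent\textbf{A criterion.} We begin with two definitions.

\begin{definition}
A compact set $E\subset\R^n$ with more than one point is \emph{replicating} if for each $\ep>0$ there is $c>0$ with the following property. For all $q\in E$ and $0<r\le1$ there are $\ell\ge cr$ and a map $\Psi:E\to E\cap B(q,r)$ such that
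\[
|\Psi(p)-\Psi(p')-\ell(p-p')|\le\ep\ell|p-p'|\qquad(p,p'\in E).
\]
\end{definition}

Suppose only that there are maps $\Psi:E\to E\cap B(q,r)$ with $|\Psi(p)-\Psi(p')|\ge cr|p-p'|$, for a fixed $c>0$. By a theorem of Falconer \cite[Theorem 3.2]{F97}, the Hausdorff and box dimensions of $E$ then have a common value $d$, and $\Ha^d(E)<\infty$. Clearly also
\begin{equation}\label{lower}
\Ha^d(E\cap B(q,r))\ge(cr)^d\,\Ha^d(E).
\end{equation}
This applies to replicating sets and, by \eqref{bd}, to regular Cantor sets. Hausdorff dimension is therefore additive on products of such sets. In particular $\dim_H(K_1\times K_2)=s$.

\begin{definition}
For a finite set $P\subset\R^2$, let $\sep P$ be the least distance between two of its points. For a linear map $\pi:\R^2\to\R$ and $N\ge2$ put
\[
f_\pi(P)=\frac{\diam\pi(P)}{\sep P},\qquad \omega_N(\pi)=\inf\{f_\pi(P):\ P\subset E,\ \#P=N\}.
\]
We say that $\pi$ \emph{collapses} $E$ if $\omega_N(\pi)=0$ for all $N$.
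\end{definition}

Note that $f_\pi(P)$ is invariant under homotheties of $P$, and that $\omega_N$ is nondecreasing in $N$. The next proposition adapts the density argument of \cite{Er,PSS}.

\begin{proposition}\label{crit}
Let $E\subset\R^2$ be replicating, of dimension $d>0$.

\emph{(a)} Let $\Phi$ be a real $C^1$ function on an open set $U$, and let $A$ be the set of $q\in E\cap U$ such that $D\Phi(q)$ collapses $E$. Then $\Ha^d(\Phi(A))=0$.

\emph{(b)} If $\Ha^d(E)>0$ and a linear map $\pi$ does not collapse $E$, then $\Ha^d(\pi(E))>0$.
\end{proposition}

\begin{proof}
(a) The statement is local, so we may assume that $U=\R^2$ and that $\Phi$ is Lipschitz with constant $\Lambda$. Let $m=\Ha^d|_E$ and let $\nu$ be its image under $\Phi$. Sets of $m$-measure zero have $\Ha^d$-null images. So we may assume $m\neq0$, and \eqref{lower} gives $m(B(p,r))\ge c_0r^d$ for $p\in E$ and $r\le1$. Consider the closed sets
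\[
X_M=\{p\in E:\ \nu(B(\Phi(p),\delta))\le M\delta^d\text{ for all }\delta>0\},\qquad M\in\mathbb{N}.
\]
Their complement in $E$ is mapped to points where the upper $d$-density of $\nu$ is infinite, and such points form an $\Ha^d$-null set \cite[Proposition 2.2]{F97}. By \cite[Theorem 6.2]{Ma95}, $m$-almost every $q\in X_M$ satisfies
\begin{equation}\label{dens}
m(B(q,r)\setminus X_M)=o(r^d)\qquad(r\to0).
\end{equation}
It remains to show that no such $q$ lies in $A$.

Suppose one does. Given $N$, choose $P\subset E$ with $N$ points and $f_{D\Phi(q)}(P)<1$, and put $h=\sep P$. Fix $\ep$ small in terms of $P$. For all small $r$, the map $\Psi$ of Definition 1 satisfies
\[
\sep\Psi(P)\ge\ell h/2,\qquad\diam\Phi(\Psi(P))\le2\ell h.
\]
Let $\delta=\ell h/4$, so that $chr/4\le\delta\le r$. The $N$ balls $B(p,\delta)$, $p\in\Psi(P)$, are disjoint and lie in $B(q,2r)$. Each has measure at least $c_0\delta^d$. By \eqref{dens}, for small $r$ one of them contains a point $p^*\in X_M$. All $N$ balls are mapped into $B(\Phi(p^*),(8+2\Lambda)\delta)$. Hence $Nc_0\le M(8+2\Lambda)^d$, which is false for large $N$.

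(b) Let $\omega_N(\pi)=\eta>0$. If $V\subset\R$ has diameter at most $\delta$, then $E\cap\pi^{-1}(V)$ does not contain $N$ points that are $2\delta/\eta$-separated. So it is covered by $N$ sets of diameter at most $4\delta/\eta$. It follows that $\Ha^d(E)\le N(4/\eta)^d\Ha^d(\pi(E))$.
\end{proof}

\noindent\textbf{The non-resonant case.} We first linearize one map of each system. Let $F=F_1\circ F_1$, with fixed point $x_0$, and let $\lambda=F'(x_0)\in(0,1)$. The series $\sum_{j\ge0}(\log F'(F^j(x))-\log\lambda)$ converges in the $C^\alpha$ norm. Hence $h(x)=\lim_n\lambda^{-n}(F^n(x)-x_0)$ is a $C^{1+\alpha}$ diffeomorphism of $J_1$ onto an interval, and $h\circ F=\lambda h$.

Conjugation by $h$ preserves the dimension, the numbers $\chi_1(u)$, the estimate \eqref{bd} and the exponential shrinking of cylinders. It also preserves the conclusion of Theorem \ref{nonres}. So in the next two lemmas we assume that the pair is non-resonant and that
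\[
F(x)=\lambda x,\qquad G(y):=G_1\circ G_1(y)=\gamma y.
\]
Put $E=K_1\times K_2$ and $T_a(x,y)=(x,ay)$. The first lemma is a soft form of the renormalization of relative scales used in \cite{MY,PSh}.

\begin{lemma}\label{zoom}
For all $a,\ep>0$ there is $c>0$ with the following property. For all $q\in E$ and $0<r\le1$ there are $\ell\ge cr$ and $\Psi:E\to E\cap B(q,r)$ such that
\[
|\Psi(p)-\Psi(p')-\ell\,T_a(p-p')|\le\ep\ell|p-p'|\qquad(p,p'\in E).
\]
In particular, $E$ is replicating.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$. We claim that there are words $u,v$ such that the group $\Z\chi_1(u)+\Z\chi_2(v)$ meets every interval of length $\delta/2$. Otherwise all these groups are cyclic, with generators at least $\delta/2$. Fix $u_0,v_0$ and an integer $n\ge2\max\{|\chi_1(u_0)|,|\chi_2(v_0)|\}/\delta$. Then every $\chi_1(u)$ is an integer multiple of $\chi_2(v_0)/n!$, and every $\chi_2(v)$ is an integer multiple of $\chi_1(u_0)/n!$. So the pair is resonant, a contradiction.

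Replacing $u,v$ by $uu,vv$, we may assume that $F_u$ and $G_v$ are increasing, and that the group meets every interval of length $\delta$. Since $\chi_1(u)$ and $\chi_2(v)$ are negative, the set
\[
\Sigma=\{i\chi_2(v)-j\chi_1(u):\ i,j\ge0\}
\]
is dense in the closure of this group.

Choose $k$ so large that the right side of \eqref{bd} is less than $\delta$ on each of the intervals $F^k(J_1)$, $F_u^k(J_1)$, $G^k(J_2)$, $G_v^k(J_2)$. Let $F_w$ be increasing, let $j\ge0$, and put $\tilde F=F_w\circ F_u^{j+k}\circ F^k$. Apply \eqref{bd} to $F_w\circ F_u^{j+k}$ on $F^k(J_1)\ni0$, and then to $F_w\circ F_u^j$ at the points $F_u^k(0)$ and $x_u$. This shows that, everywhere on $J_1$, $\log\tilde F'$ is within $2\delta$ of
\[
L_1=\log F_w'(x_u)+j\chi_1(u)+b_1,
\]
where $b_1=\log(F_u^k)'(0)+k\log\lambda$ does not depend on $w$ or $j$. In the same way, for $\tilde G=G_{w'}\circ G_v^{i+k}\circ G^k$, the function $\log\tilde G'$ is within $2\delta$ of
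\[
L_2=\log G_{w'}'(y_v)+i\chi_2(v)+b_2 .
\]

Given $q$ and $r$, choose increasing maps $F_w,G_{w'}$ with derivatives comparable to $r$ and with $F_w(K_1)\times G_{w'}(K_2)\subset B(q,r)$. To do so, take prefixes of addresses of the coordinates of $q$, and append one orientation-reversing letter if necessary. Then $\log G_{w'}'(y_v)-\log F_w'(x_u)$ lies in a bounded interval independent of $q$ and $r$. By compactness, a fixed finite subset of $\Sigma$ suffices to achieve $|L_2-L_1-\log a|<2\delta$. So $i$ and $j$ can be taken bounded. If $\delta$ is small enough, $\Psi=\tilde F\times\tilde G$ and $\ell=e^{L_1}$ have the required properties.
\end{proof}

\begin{lemma}\label{collapse}
Every linear map $\pi:\R^2\to\R$ collapses $E$.
\end{lemma}

\begin{proof}
The set $E$ has infinite horizontal and vertical sections, so the coordinate projections collapse it. It remains to consider $\pi_t$ with $t\ne0$. Write $\omega_N(t)=\omega_N(\pi_t)$. Letting $\ep\to0$ in Lemma \ref{zoom}, we get $\omega_N(t)\le f_{\pi_t}(T_aP)$ for every $N$-point set $P\subset E$. Since $\pi_t\circ T_a=\pi_{at}$ and $\sep T_aP\ge\min\{1,a\}\sep P$, this gives
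\begin{equation}\label{transfer}
\omega_N(t)\le\max\{1,1/a\}\,\omega_N(at)\qquad(a>0).
\end{equation}
So it suffices to treat one value $t_0$ of each sign.

Take a rectangle with sides parallel to the axes and vertices in $E$. Its two diagonals provide a value $t_0$ of either sign and distinct points $p,q\in E$ with $\pi_{t_0}(p)=\pi_{t_0}(q)$. Thus $\omega_2(t_0)=0$.

Suppose that $\omega_N(t_0)=0$. Given $\eta>0$, choose an $N$-point set $P\subset E$ with $f_{\pi_{t_0}}(P)<\eta$. Let $P_n=\Psi_n(P)$, where $\Psi_n$ is given by Lemma \ref{zoom} with $a=1$, centre $p$ and $\ep=r=1/n$. Pick $p_n\in P_n$. Since $p_n\to p$, there are $t_n\to t_0$ with $\pi_{t_n}(p_n)=\pi_{t_n}(q)$. For large $n$, adding $q$ to $P_n$ changes neither its separation nor its image under $\pi_{t_n}$. Hence
\[
\omega_{N+1}(t_n)\le f_{\pi_{t_n}}(P_n\cup\{q\})=f_{\pi_{t_n}}(P_n)\longrightarrow f_{\pi_{t_0}}(P)<\eta.
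\]
By \eqref{transfer}, $\omega_{N+1}(t_0)\le\eta$. As $\eta$ is arbitrary, this completes the induction.
\end{proof}

Theorem \ref{nonres} follows from the two lemmas and Proposition \ref{crit}(a).\qed

\medskip
\noindent\textbf{Remark.} For middle Cantor sets with $\log\lambda/\log\gamma$ irrational there is a quick check, in the spirit of \cite{Fa}. The Hausdorff content $H(t)=\Ha^s_\infty(C_\lambda+tC_\gamma)$ is upper semicontinuous, and $H(1)=0$ by Theorem 2.13 of \cite{Er}. Splitting into $2^{n+m}$ cylinders gives $H(t)\le(\lambda^n/\gamma^m)^{\dim_HC_\gamma}H(t\gamma^m/\lambda^n)$. Letting $\gamma^m/\lambda^n\to1/t$ shows that $H(t)=0$ for all $t>0$.

\medskip
\noindent\textbf{Quotients of self-similar measures.} The next proposition is the main ingredient of Theorem \ref{res}.

\begin{proposition}\label{quot}
For $i=1,2$, let $X_i$ be the attractor of a strongly separated system $\{r_ix+a\}_{a\in A_i}$ with $0<r_i<1$ and $\#A_i\ge2$. Let $\mu_i$ be the self-similar measure with equal weights, and put $\sigma_i=\dim_HX_i$ and $\sigma=\sigma_1+\sigma_2$. Let $\nu$ be the image of $\mu=\mu_1\times\mu_2$ under $R(x,y)=x/y$.

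\emph{(a)} If $r_1=r_2$, every Borel set of positive $\nu$-measure has dimension at least $\min\{1,\sigma\}$.

\emph{(b)} If $\sigma>1$, then $\nu$ is absolutely continuous.
\end{proposition}

Part (a) is a variant of results of B\'ar\'any \cite{Ba}, which rest on the local linearization method of Hochman and Shmerkin \cite{HS}. Statements like (b) were known under stronger dimension hypotheses, see \cite{BY}. Step 3 below uses Falconer's estimate for exceptional projections \cite{F82}. Step 4 sums $L^1$ norms over scales, as is done for linear projections in \cite{ARW,JS}. What makes the argument work here is that the direction in which $R$ projects near a point is determined by the value of $R$ at that point. Regularity of $\nu$ can therefore be fed back into itself.

\begin{proof}
Cutting $X_2\setminus\{0\}$ into countably many cylinders, we may assume $0\notin X_2$. Recall that $\mu_i(B(x,\delta))\le C\delta^{\sigma_i}$. Let $\eta_z$ be the image of $\mu$ under $(x,y)\mapsto x-zy$, and let
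\[
d(z)=\liminf_{\delta\to0}\frac{\log\nu(B(z,\delta))}{\log\delta}.
\]
Then $\sigma_1\le d(z)\le1$ for $\nu$-almost all $z$, the first inequality by Fubini's theorem. If $d\ge\kappa$ almost everywhere, then sets of dimension less than $\kappa$ are $\nu$-null.

For a finite measure $\tau$ on $\R$ put $\|\tau\|_\delta^2=\sum_{j\in\Z}\tau([j\delta,(j+1)\delta))^2$. The quantity $\|\tau\|_\delta$ is subadditive in $\tau$. It changes by a bounded factor if we apply an isometry, multiply $\delta$ by a bounded factor, or move mass by $O(\delta)$. We also have the standard bounds
\begin{equation}\label{l2}
\int\tau(B(z,\delta))\,d\tau(z)\le C\|\tau\|_\delta^2,\qquad \|\tau\|_\delta^2\le C\delta\int_{|\xi|\le1/\delta}|\hat\tau(\xi)|^2\,d\xi .
\end{equation}

Let $r_1^k$ and $r_2^l$ be the largest powers of $r_1$ and $r_2$ not exceeding $2^{-n}$. The numbers $\theta_n=r_2^l/r_1^k$ are bounded away from $0$ and $\infty$. Let $\mathcal{Q}_n$ be the partition of $X_1\times X_2$ into products of cylinders of levels $k$ and $l$. For $Q\in\mathcal{Q}_n$, let $\nu_Q$ be the image under $R$ of the normalized restriction of $\mu$ to $Q$. Suppose that $z$ is within $O(2^{-n})$ of $R(Q)$, and let $y_Q$ be the second coordinate of a point of $Q$. On $Q$ we have $x-zy=O(2^{-n})$, and so
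\[
\frac xy=z+\frac{x-zy}{y}=z+\frac{x-zy}{y_Q}+O(4^{-n}).
\]
By self-similarity we obtain the following.
\begin{quote}
$(*)$ The measure $\nu_Q$ arises from $\eta_{\theta_nz}$ by applying an affine map of ratio comparable to $2^{-n}$ and then moving mass by $O(4^{-n})$.
\end{quote}

\emph{Step 1.} Put $e_n(z)=\|\eta_{\theta_nz}\|_{2^{-n}}^2$. We show that
\begin{equation}\label{feed}
d(z)\ge\liminf_{n\to\infty}\frac{-\log_2e_n(z)}{n}\qquad\text{for $\nu$-almost all }z.
\end{equation}
For a dyadic interval $I$ of length $2^{-n}$, let $m_I$ be the total $\mu$-measure of those $Q\in\mathcal{Q}_n$ for which $R(Q)$ meets the tripled interval $3I$. Then $\sum_Im_I\le C$, and $m_I\le\nu(B(z,C2^{-n}))$ for $z\in I$. By $(*)$, each of these $Q$ satisfies $\|\nu_Q\|_{4^{-n}}^2\le C\inf_Ie_n$. Hence, by \eqref{l2} and subadditivity,
\[
\int_I\nu(B(z,4^{-n}))\,d\nu(z)\le C\big\|\nu|_{3I}\big\|_{4^{-n}}^2\le Cm_I^2\inf_Ie_n.
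\]
Dividing by $m_I\inf_Ie_n$ and summing over the $I$ with $m_I>0$, we get
\[
\int\frac{\nu(B(z,4^{-n}))}{\nu(B(z,C2^{-n}))\,e_n(z)}\,d\nu(z)\le C.
\]
By the Borel--Cantelli lemma, for almost every $z$ the integrand is at most $n^2$ for all large $n$. Taking logarithms shows that $2d(z)$ is at least $d(z)$ plus the right side of \eqref{feed}. This proves \eqref{feed}.

\emph{Step 2: proof of (a).} Let $r_1=r_2=r$, so that $\theta_n=1$. The measure $\eta_z$ is self-similar, with ratio $r$, equal weights and translations $a-za'$, where $(a,a')\in A_1\times A_2$. We use the case $q=2$ of Shmerkin's theorem \cite[Theorem 6.2]{Sh}. It says that
\[
\lim_{\delta\to0}\frac{\log\|\eta_z\|_\delta^2}{\log\delta}=\min\{1,\sigma\},
\]
provided that, for some $L$ and infinitely many $n$, the translations corresponding to distinct words of length $n$ differ by at least $r^{Ln}$.

Each such difference has the form $x-zy$, where $(x,y)$ takes at most $r^{-2\sigma n}$ values. By strong separation, $|(x,y)|\ge cr^n$. For bounded $z$, $L\ge2$ and large $n$, the inequality $|x-zy|<r^{Ln}$ forces $|y|\ge c'r^n$. It thus confines $z$ to an interval of length $Cr^{(L-1)n}$. So the hypothesis fails only on a set of dimension at most $2\sigma/(L-1)$, for every $L$. This set has dimension zero and is $\nu$-null. Now \eqref{feed} gives $d\ge\min\{1,\sigma\}$ almost everywhere, which proves (a).

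\emph{Step 3.} From now on $\sigma>1$. Let $\kappa\in[\sigma_1,1]$ be the $\nu$-essential infimum of $d$, and put
\[
S_u(z)=\int|\hat\eta_z(\xi)|^2(1+|\xi|)^{u-1}\,d\xi .
\]
We claim that for $0<u<\kappa+\sigma-1$,
\begin{equation}\label{sob}
\sup_{n\ge1}n^{-2}S_u(\theta_nz)<\infty\qquad\text{for $\nu$-almost all }z.
\end{equation}
Choose $0<\kappa'<\kappa$ with $u<\kappa'+\sigma-1$. The sets $\{z:\nu(B(z,\delta))\le M\delta^{\kappa'}\text{ for all }\delta>0\}$ exhaust almost all of $\nu$. Let $\nu_0$ be the restriction of $\nu$ to one of them. It gives mass $O(\delta^{\kappa'})$ to each interval of length $\delta$.

By Plancherel's theorem and the bound for $\mu_i$ on balls, $\int_{-T}^T|\hat\mu_i|^2\le CT^{1-\sigma_i}$ for $T\ge1$. The same bound holds for the derivative of $\hat\mu_2$, which is a multiple of the Fourier transform of $y\,d\mu_2(y)$. Since $\sup_{[j,j+1]}|g|^2\le\int_j^{j+1}(2|g|^2+|g'|^2)$ for smooth $g$, it follows that
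\[
\sum_{|j|\le T}\ \sup_{[j,j+1]}|\hat\mu_2|^2\le CT^{1-\sigma_2}.
\]
For $|\xi|\ge1$, the set of $z$ with $\theta_nz\xi\in[j,j+1]$ has $\nu_0$-measure $O(|\xi|^{-\kappa'})$, and only $|j|\le C|\xi|$ occur. Therefore
\[
\int|\hat\mu_2(\theta_nz\xi)|^2\,d\nu_0(z)\le C|\xi|^{1-\sigma_2-\kappa'}.
\]
Now $|\hat\eta_z(\xi)|=|\hat\mu_1(\xi)||\hat\mu_2(z\xi)|$. Summing over dyadic ranges of $\xi$ gives
\[
\int S_u(\theta_nz)\,d\nu_0(z)\le C\sum_{j\ge0}2^{j(u+1-\sigma-\kappa')}<\infty,
\]
uniformly in $n$. So $\sum_nn^{-2}S_u(\theta_nz)$ is $\nu_0$-integrable, and \eqref{sob} follows.

By \eqref{l2}, $e_n(z)\le C2^{-n\min\{1,u\}}S_u(\theta_nz)$. Thus \eqref{feed} and \eqref{sob} give $\kappa\ge\min\{1,\kappa+\sigma-1\}$. Since $\sigma>1$, this forces $\kappa=1$. Hence \eqref{sob} holds for every $u<\sigma$.

\emph{Step 4: proof of (b).} Fix $u\in(1,\sigma)$, and note that $u<2$. The function $S_u$ is lower semicontinuous, so the set
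\[
Y=\{z:\ S_u(\theta_nz)\le Mn^2\text{ for all }n\ge1\}
\]
is closed. By \eqref{sob}, it suffices to show that $\nu|_Y$ is absolutely continuous for each $M$. Let $\nu_n$ be the sum of $\mu(Q)\nu_Q$ over those $Q\in\mathcal{Q}_n$ for which $R(Q)$ meets $Y$. Then $\nu|_Y\le\nu_{n+1}\le\nu_n$.

Let $\psi\ge0$ be smooth, even and compactly supported, with integral one. Put $\psi_\delta(x)=\delta^{-1}\psi(x/\delta)$ and $\delta_n=2^{-3n/2}$. Take one of these $Q$, and apply $(*)$ with a point $z\in R(Q)\cap Y$. Moving mass by $O(4^{-n})$ changes a convolution with $\psi_{\delta_n}$ or $\psi_{\delta_{n+1}}$ by $O(2^{-n/2})$ in $L^1$. After an affine change of variable we get
\[
\|\nu_Q*(\psi_{\delta_{n+1}}-\psi_{\delta_n})\|_1\le C2^{-n/2}+\|\eta_{\theta_nz}*(\psi_{\ep'}-\psi_\ep)\|_1,
\]
with $\ep,\ep'$ comparable to $2^{-n/2}$. The last function is supported in a fixed interval, so its $L^1$ norm is at most a constant times its $L^2$ norm. Moreover,
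\[
|\hat\psi(\ep'\xi)-\hat\psi(\ep\xi)|\le C\min\{1,\ep|\xi|\}\le C(\ep|\xi|)^{(u-1)/2}.
\]
The last term is therefore at most $C\ep^{(u-1)/2}S_u(\theta_nz)^{1/2}\le Cn2^{-n(u-1)/4}$.

It follows that the functions $g_n=|\nu_n*(\psi_{\delta_{n+1}}-\psi_{\delta_n})|$ have summable $L^1$ norms. Since $\nu_{n+1}*\psi_{\delta_{n+1}}\le\nu_n*\psi_{\delta_n}+g_n$, we have, for all $n$,
\[
\nu|_Y*\psi_{\delta_n}\le\nu_n*\psi_{\delta_n}\le g:=\nu_1*\psi_{\delta_1}+\sum_{j\ge1}g_j\in L^1 .
\]
Letting $n\to\infty$ gives $\nu|_Y\le g\,d\Le$.
\end{proof}

\noindent\textbf{The resonant case.} Now let $K_1,K_2$ be affine and resonant, and put $E=K_1\times K_2$. After translations we may assume that $0\in K_1\cap K_2$.

\begin{lemma}\label{copies}
There are $\beta\in(0,1)$ and $C>0$ such that, for every $n\ge1$, each point of $K_1$ is within $C\beta^n$ of a point $F_u(0)$ with $F_u'=\beta^n$. The same holds for $K_2$. Consequently $E$, $D_1$, $D_2$ and $D_1\times D_2$ are replicating.
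\end{lemma}

\begin{proof}
By resonance there is a number $\beta$ that is a positive even power of each $F_i'$ and of each $G_j'$, say $\beta=(F_i')^{p_i}$. Let $m$ be the number of maps $F_i$. We may assume $n\ge m$. Given $x\in K_1$, let $w$ be the longest prefix of an address of $x$ with $|F_w'|\ge\beta^{n-m}$. For each $i$, append fewer than $p_i$ copies of the letter $i$, so that the number of its occurrences becomes divisible by $p_i$. The derivative is now $\beta^{n'}$ with $n'\le n$. Appending $p_1(n-n')$ copies of the letter $1$ gives $u$. Both $x$ and $F_u(0)$ lie in $F_w(K_1)$, which has diameter $O(\beta^n)$.

For the last assertion, use the homotheties $F_u\times G_v$ for $E$, and the homotheties $x\mapsto\beta^nx+F_u(0)-F_{u'}(0)$ for $D_1$, where all the words have derivative $\beta^n$. Treat $D_2$ in the same way, and take products.
\end{proof}

The next lemma is the doubling argument of \cite{Er} in the present language.

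\begin{lemma}\label{double}
Suppose that there are pairs of homotheties of $E$ into itself, of the form $p\mapsto\ell_np+b_n$ and $p\mapsto\ell_n(p+\zeta_n)+b_n$, with $|\zeta_n|\to\infty$ and $\pi_t(\zeta_n)\to0$. If $t\neq0$, then $t\in Z$.
\end{lemma}

\begin{proof}
If $P\subset E$ is finite, then $P\cup(P+\zeta_n)$ is homothetic to a subset of $E$. As $n\to\infty$, the value of $f_{\pi_t}$ on this set tends to $0$ if $\#P=1$, and to $f_{\pi_t}(P)$ otherwise. So $\omega_2(\pi_t)=0$ and $\omega_{2N}(\pi_t)\le\omega_N(\pi_t)$. Hence $\pi_t$ collapses $E$, and Proposition \ref{crit}(a) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{res}]
(a) Fix a large $n$ and put $r=\beta^n$. Among the numbers $F_u(0)-F_{u'}(0)$ with $F_u'=F_{u'}'=r$, choose a maximal set $A_1$ that contains $0$ and has mutual distances greater than $r\diam D_1$. The system $\{rx+a\}_{a\in A_1}$ is strongly separated. By Lemma \ref{copies}, $D_1$ is covered by $\#A_1$ intervals of length $O(r)$. So the dimension $\sigma_1=\log\#A_1/\log(1/r)$ of its attractor is at least $\dim_HD_1-o(1)$ as $n\to\infty$. Define $A_2$ in the same way. In the notation of Proposition \ref{quot}, we have $\sigma\ge\Delta-o(1)$.

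For $\mu$-almost every point
\[
(x,y)=\sum_{j\ge0}r^j(a_j,a_j'),\qquad(a_j,a_j')\in A_1\times A_2,
\]
we have $xy\ne0$, and the digit $(0,0)$ occurs in arbitrarily long runs, arbitrarily late. We claim that then $t=-x/y\in Z$. Suppose that a run occupies the positions $k\le j<k+L$, and put $\zeta=r^{-k}\sum_{j<k}r^j(a_j,a_j')$. Concatenating the words that define the digits, we can write
\[
r^k\zeta=\big(F_U(0)-F_{U'}(0),\ G_V(0)-G_{V'}(0)\big),
\]
where all four maps have derivative $r^k$. Since $\pi_t(x,y)=0$, we have $\pi_t(\zeta)=O(r^L)$. Also $|\zeta|\to\infty$ as $k\to\infty$. Lemma \ref{double}, applied to $F_{U'}\times G_{V'}$ and $F_U\times G_V$, proves the claim.

Thus $-Z$ has full $\nu$-measure. Proposition \ref{quot} gives $\dim_HZ\ge\min\{1,\sigma\}$, and $\Le(Z)>0$ if $\sigma>1$. Now let $n\to\infty$.

(b) Let $g>0$ be a lower bound for the distances between first-level cylinders in each system, and put $D_i^*=\{x\in D_i:|x|\ge g\}$. Considering the longest common prefix of two addresses, we see that $D_1\setminus\{0\}=\bigcup_u|F_u'|D_1^*$, the empty word included. The same holds for $D_2$. Hence
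\[
\ip=\bigcup_{u,v}\frac{|F_u'|}{|G_v'|}\,\big(D_1^*/D_2^*\big).
\]
The set $D_1^*/D_2^*$ is a compact subset of $\R\setminus\{0\}$. By resonance, the factors in front of it lie in a discrete subgroup of $(0,\infty)$. So $\ip$ is relatively closed in $\R\setminus\{0\}$.

Let $t\notin\ip\cup\{0\}$. As $\ip$ is symmetric, there is $c>0$ with $|x+ty|\ge c|y|$ on $D_1\times D_2$. It follows that $\pi_t$ is bi-Lipschitz on $E$. Strong separation gives $\Ha^s(E)>0$, so $t\notin Z$. This proves that $Z\subset\ip$.

The map $R$ is locally Lipschitz on $\{y\ne0\}$. Therefore $\dim_H\ip\le\dim_H(D_1\times D_2)=\Delta$, and $\Le(\ip)=0$ if $\Delta<1$.

Let $\Delta=1$. We adapt an idea of Simon and Solomyak \cite{SS}, who treated self-similar sets with the open set condition. The set $D=D_1\times D_2$ is replicating, so $\Ha^1(D)<\infty$. We may assume $\Ha^1(D)>0$, as otherwise $\Le(\ip)=0$ trivially. Both $D_1$ and $D_2$ have positive dimension, hence dimension less than one. So $D$ has two projections of length zero. By Besicovitch's theorem \cite[Chapter 6]{F85}, almost all projections of $D$ then have length zero. By Proposition \ref{crit}(b), $\pi_{-z}$ collapses $D$ for all $z$ outside a null set $N$. Now $DR(x,y)=y^{-1}\pi_{-z}$ with $z=R(x,y)$. So Proposition \ref{crit}(a) gives $\Le(\ip\setminus N)=0$, and hence $\Le(\ip)=0$.
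\end{proof}

Corollary \ref{ae} follows at once from the two theorems.

\subsection{Applications}

\textbf{Middle Cantor sets.} Let $K_1=C_\lambda$ and $K_2=C_\gamma$ with $0<\lambda,\gamma<1/2$, so that
\[
s=\frac{\log2}{\log(1/\lambda)}+\frac{\log2}{\log(1/\gamma)}.
\]
In \cite{Er} the size of $\ip$ is left undecided between the curve $s=1/2$ and a curve given by Newhouse thickness, with the expectation that $\Le(\ip)>0$ throughout. The dividing curve turns out to be $s=\log2/\log3$.

\begin{corollary}\label{middle}
\emph{(a)} $\Le(\ip)>0$ if and only if $s>\log2/\log3$.

\emph{(b)} $\Ha^s(C_\lambda+tC_\gamma)>0$ for almost every $t$ if and only if $\log\lambda/\log\gamma$ is rational and $s\le\log2/\log3$.

\emph{(c)} Almost every orthogonal projection of $C_\lambda\times C_\lambda$ has positive $\Ha^s$ measure if and only if $\lambda\le1/9$.
\end{corollary}

\begin{proof}
The set $D_1$ is the attractor of the maps $\lambda x+a$ with $a\in\{0,\pm(1-\lambda)\}$, and similarly for $D_2$. If $\max\{\lambda,\gamma\}\ge1/3$, then one of these sets is $[-1,1]$. In that case $\Delta>1$, $s>\log2/\log3$, and $\ip$ contains an interval. Otherwise both systems are strongly separated and $\Delta=s\log3/\log2$. Thus (b) follows from Corollary \ref{ae}, and (c) is the case $\lambda=\gamma$.

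For (a), we may assume $\lambda,\gamma<1/3$. If $\Delta>1$, apply Proposition \ref{quot}(b) to $D_1$ and $D_2$. If $\Delta<1$, then $\dim_H\ip<1$. If $\Delta=1$, use Theorem \ref{res}(b) in the resonant case. In the non-resonant case, use Theorem \ref{nonres} for the pair $D_1,D_2$ and the map $R$.
\end{proof}

\noindent\textbf{The separation hypothesis.} Theorem \ref{nonres} and Theorem \ref{res}(a) need no separation. One might hope that Theorem \ref{res}(b) holds under the open set condition, but it does not.

\begin{proposition}\label{example}
There is a homogeneous affine Cantor set $K$ with the open set condition such that, for $K_1=K_2=K$, we have $\Delta<1$ and $\Le(Z)>0$.
\end{proposition}

\begin{proof}
Let $b=1000$. Let $(e_j)_{j\ge1}$ be a sequence in $W=\{\pm1,\pm2,\pm3\}$ that contains every finite word over $W$. Put $\tau_k=\sum_{j\ge1}e_{k+j}b^{-j}$, so that $1/2000<|\tau_k|\le3/999$. Let $K$ be generated by the maps $(x+c)/b$ with digits $c\in\{0,\tau_0,10,11,13\}$. There are $21$ differences of digits, so $\Delta\le2\log21/\log1000<1$.

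For words $u,u'$ of the same length $n$, put $a(u,u')=b^n(F_u(0)-F_{u'}(0))$. Appending a letter to each word replaces $a$ by $ba+d$, where $d$ is the difference of the new digits. The first nonzero value of $a$ is either $\pm\tau_0$ or at least $1$ in modulus. If $|a|\ge1/2$, then $|ba+d|\ge1/2$. If $a=\tau_k$, then $ba+d=\tau_{k+1}+e_{k+1}+d$. This equals $\tau_{k+1}$ when $d=-e_{k+1}$, and has modulus at least $1/2$ for every other difference $d$. The case $a=-\tau_k$ is symmetric. So $|a(u,u')|>1/2000$ whenever $u\ne u'$. Thus the identity is not in the closure of $\{F_u^{-1}\circ F_{u'}:u\ne u'\}$, and the open set condition holds by \cite{BG,Sc}.

Every element of $W$ is a difference of digits. Hence every number
\begin{equation}\label{rel}
b^n\tau_k+\sum_{j=1}^nd_jb^{n-j},\qquad d_j\in\{0,\pm1,\pm2,\pm3,\pm10,\pm11,\pm13\},
\end{equation}
has the form $a(u,u')$.

Let $X$ be the set of sums $\sum_{j\ge1}c_jb^{-j}$ with integers $|c_j|\le16$. It is strongly separated, and $2\dim_HX=2\log33/\log1000>1$. Each integer $c$ with $|c|\le16$ can be written as $e'+d$, with $e'\in W$ and $d$ as in \eqref{rel}. For $c=1$ we take $d=0$. Suppose that $x\in X$ has $c_j=1$ for $n<j\le n+L$. Write $c_j=e_j'+d_j$, and choose $k$ with $e_{k+j}=e_j'$ for all $j\le n+L$. Then the number \eqref{rel} is within $O(b^{-L})$ of $b^nx$.

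Almost every $(x,y)\in X\times X$ has $xy\ne0$ and has such runs in both coordinates at once, with $n$ and $L$ arbitrarily large. We obtain vectors
\[
\zeta=(a(u,u'),a(v,v'))=b^n(x,y)+O(b^{-L}).
\]
Adding a common prefix to $u$ and $u'$ does not change $a(u,u')$, so we may take the four words of equal length. Lemma \ref{double} now gives $-x/y\in Z$. By Proposition \ref{quot}(b), $\Le(Z)>0$.
\end{proof}

Two questions remain open. First, we have no formula for the size of $Z$ for resonant pairs that are nonlinear or lack strong separation. Second, we do not know whether the set $\ip$ of the four-corner set contains an interval for every $\lambda>1/9$. Liang \cite{Li} proved that it does for $\lambda>0.15512\ldots$ An answer cannot come from the hypotheses of Proposition \ref{quot}(b) alone, since Miwa \cite{Mi} has given sets satisfying them whose quotient is nowhere dense.

\end{document}
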